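# Hardness of decision tree learning and testing, directly from 3SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koch, Strassle and Tan proved under randomized ETH that learning $(\log n)$-juntas by DNFs, and hence properly learning size-$n$ decision trees, takes time $n^{\tilde\Omega(\log\log n)}$. We prove a stronger bound in about a page, by a direct reduction from 3SAT that uses no inapproximability theorem and no hash families. We also reprove their second main result, on testing, without PCPs or imported XOR lemmas. The second construction gives an $n^{\Omega(\log n/\log\log n)}$ lower bound for proper learning, close to the $n^{O(\log n)}$ upper bound.

## 1. Introduction

In both problems below, the input is a circuit for $f:\{0,1\}^n\to\{0,1\}$ and a circuit that samples a distribution $\mathcal D$ from $n$ fair bits. All our instances have size $\mathrm{poly}(n)$. We say that $f$ is a junta or a tree *under* $\mathcal D$ if it agrees with one on the support of $\mathcal D$. The *error* of a hypothesis $F$ is $\Pr_{x\sim\mathcal D}[F(x)\ne f(x)]$. Algorithms may be randomized, with success probability $2/3$. Logarithms are base 2.

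- **DT-Construction$(s,\varepsilon)$.** Given that $f$ is a size-$s$ decision tree under $\mathcal D$, output a decision tree of any size with error at most $\varepsilon$.
- **DT-Estimation$(d,\varepsilon)$.** Decide whether $f$ is a depth-$d$ tree under $\mathcal D$, or every depth-$d$ tree has error greater than $\varepsilon$.

Lower bounds for the first problem apply to PAC learning, since the circuits supply labelled examples.

By the sparsification lemma [IPZ], randomized ETH is equivalent to the following statement: for some $\delta>0$, 3SAT with $m$ clauses has no randomized $O(2^{\delta m})$-time algorithm. This is the only outside result we use.

### Known results

Ehrenfeucht and Haussler [EH] learn size-$s$ trees properly in time $\mathrm{poly}(n^{\log s},1/\varepsilon)$. Alekhnovich et al. [ABFKP] ruled out polynomial time under randomized ETH. Under the same hypothesis, Koch, Strassle and Tan proved two main results.

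**Theorem A** ([KST, Theorems 1 and 2]). *DT-Construction$(n,1/n)$ requires time $n^{\tilde\Omega(\log\log n)}$, even if $f$ is a $(\log n)$-junta under $\mathcal D$ and the output may be a DNF.*

**Theorem B** ([KST, Theorem 4]). *DT-Estimation$(d,\varepsilon)$ requires time $\exp(d^{\Omega(1)})$, even if $\varepsilon=\frac12-\exp(-d^{\Omega(1)})$ and the second case extends to trees of depth $\Omega(d\log d)$.*

The proof of Theorem A starts from Lin's inapproximability theorem for parameterized Set Cover [L]. It amplifies the gap with parities, which it analyses through restrictions and the average width of a DNF. Bshouty [B] extended the theorem to monotone targets, also starting from Lin's theorem. Guruswami and Ren [GR] and Lin and Zheng [LZ] recently gave stronger Set Cover reductions based on hash families. The one in [GR] is particularly short.

The proof of Theorem B uses the PCP-based hardness of Set Cover [DS, M], two XOR lemmas [BKLS, D], and a separate analysis of trees that may abort.

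For weak learning, [KST24] rules out polynomial time under $\mathrm{W}[1]\neq\mathrm{FPT}$. When the output tree must have polynomial size, that paper obtains $n^{(\log n)^{\Omega(1)}}$ under ETH and $n^{\Omega(\log n)}$ under Gap-ETH. Nearly tight bounds for learning from random examples are also known under a cryptographic assumption [LWE].

### What is new

We state our results as unconditional reductions. Lin and Zheng [LZ] mention a recently announced refutation of ETH. We have not examined it and do not use it, and the reductions hold whatever the status of ETH.

**Theorem 1.** *Suppose DT-Construction$(n,1/n)$ can be solved in time $n^{(\log n)^{1/7}}$ when $f$ is a $(\log n)$-junta under $\mathcal D$ and the output may be any DNF. Then 3SAT with $m$ clauses can be solved in randomized time $2^{O(m^{8/9})}$.*

This implies Theorem A.

**Theorem 2.** *Fix an integer $c\ge1$. A deterministic polynomial-time reduction maps each 3-CNF $\varphi$ with sufficiently many clauses $m$ to an instance $(f,\mathcal D)$ such that, with $d=m^3$:*

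- *if $\varphi$ is satisfiable, $f$ is a depth-$d$ tree under $\mathcal D$;*
- *otherwise, every tree of depth at most $d^c$ has error greater than $\frac12-2^{-d^{1/3}}$.*

So this gap problem is NP-hard, and it requires time $2^{\Omega(d^{1/3})}$ under randomized ETH. Taking $c=2$ gives Theorem B.

The construction for Theorem 2 also yields the following bound, which to our knowledge is new.

**Theorem 3.** *Fix $0<\varepsilon<1/2$. If DT-Construction$(n,\varepsilon)$ can be solved in time $\tau(n)\le n^{\log n}$, with $\tau$ time-constructible, then 3SAT can be solved in randomized time $\mathrm{poly}(n,\tau(n))$, where $n=2^{\Theta(\sqrt{m\log m})}$. In particular, under randomized ETH the problem requires time $n^{\Omega(\log n/\log\log n)}$.*

**The simplification.** The main point of this paper is the proof of Theorem 1, in Section 2. The Set Cover theorem is replaced by one observation: all conflicts among $h$ partial assignments survive if each keeps only $h$ suitably chosen literals. The analysis of the parity gadget becomes one union bound and one pigeonhole step. The reduction of [GR], run with growing parameters, should also improve the exponent in Theorem A. Our proof avoids its intermediate CSP and its perfect hash families.

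**Credit.** Indexing constraints by small unsatisfiable templates is the principle behind [GR, LZ]. Our templates come from deleting literals instead of hashing. The parity gadget is from [ABFKP, KST]. Discarding wide terms, and coupling a positive example with a negative one, appear in [B].

Section 3 combines standard linear fingerprints with garbling in the style of Yao. Following a satisfying assignment through a table of pointers is familiar from work on automating resolution [AM, dR], and was applied to monotone learning in [CRGS]. Our XOR step is a version of Shaltiel's argument for fair decision trees [S], and we prove it in full.

## 2. Proof of Theorem 1

Let $\varphi$ be a 3-CNF with $m$ clauses, and so with at most $3m$ variables. Split the clauses into $k$ groups of at most $\lceil m/k\rceil$ clauses each.

A **piece of type $i$** is an assignment to the variables of group $i$ that satisfies that group. We view it as a set of literals tagged with $i$. There are at most $k\,8^{\lceil m/k\rceil}$ pieces.

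Two sets of literals **clash** if one contains the negation of a literal in the other. A **solution** consists of one piece of each type, with no two clashing. Thus $\varphi$ is satisfiable exactly when a solution exists.

### Sketches

Fix an integer $h$. Consider lists of at most $h$ sets, where each set has at most $h$ literals and is tagged with a type. Such a list is a **sketch** if one cannot choose from it one set of each type without a clash. A sketch **fits** a piece if the piece contains a listed set of its own type.

**Lemma 4.**

(a) *No sketch fits all the pieces of a solution.*

(b) *If $\varphi$ is unsatisfiable, then for any $h$ or fewer pieces, some sketch fits them all.*

*Proof.* (a) The listed sets contained in those pieces would give one set of each type without a clash.

(b) For each clashing pair of the given pieces, mark two opposite literals, one in each piece. Delete all unmarked literals. Each piece keeps fewer than $h$ literals, and every clashing pair still clashes. Since there is no solution, the trimmed pieces form a sketch. It fits the original pieces. ∎

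### The examples

Let $y$ be a Boolean matrix with one row for each piece and $\ell\ge2$ columns, chosen uniformly subject to every row having even parity.

For a column $j$ and a sketch $S$, let $e_{j,S}$ be the matrix whose ones lie in column $j$, in exactly the rows of the pieces that $S$ does not fit. List these matrices over all pairs $(j,S)$. Repeat some entries to round the length of the list up to the next power of two, $L$. Let $e$ be a uniform entry of the list, independent of $y$.

A labelled example is
$$(y,\,1)\qquad\text{or}\qquad(y\oplus e,\,0),$$
each with probability $1/2$. Let $\mathcal D$ be the distribution of its matrix. Let $f(x)=1$ exactly when all rows of $x$ are even.

**Lemma 5.**

(a) *If $\varphi$ is satisfiable, then $f$ gives the label of every example, and $f$ is a $k\ell$-junta under $\mathcal D$.*

(b) *If $\varphi$ is unsatisfiable, then every DNF $F$ with at most $2^{h\ell/2-1}$ terms mislabels a random example with probability at least $1/(4L)$.*

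*Proof.* (a) Fix a solution. Its $k$ rows are all even in $y$. By Lemma 4(a), at least one of them is odd in $y\oplus e$.

(b) Any $\ell-1$ entries of a row of $y$ are independent fair bits. So $q$ distinct literals from one row all hold with probability at most $2^{-q/2}$. The rows are independent, so a term with more than $h\ell$ literals holds with probability at most $2^{-h\ell/2}$. By a union bound, with probability at least $1/2$ the matrix $y$ satisfies no such term of $F$.

Fix such a $y$, and suppose $F(y)=1$. Then $y$ satisfies a term with at most $h\ell$ literals. Some column $j$ contains at most $h$ of these literals. By Lemma 4(b), some sketch $S$ fits the pieces indexing their rows. Adding $e_{j,S}$ changes no variable of the term, so $F(y\oplus e_{j,S})=1$.

Since $e=e_{j,S}$ with probability at least $1/L$,
$$\Pr[F(y)=0]+\Pr[F(y\oplus e)=1]\ \ge\ \frac1{2L}.$$
The left side is twice the probability of mislabelling. ∎

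### The reduction

Repeat clauses until $m=r^9$ for an integer $r$. This increases $m$ by a factor of $1+o(1)$. Set
$$k=r^2,\qquad h=4r^3,\qquad \ell=4r^5,\qquad n=2^{k\ell}=2^{4r^7}.$$
The matrix has at most $k\ell\,8^{m/k}=n^{3/4}\log n$ entries. Pad it with zeros to $n$ variables. Lemma 5 still holds, since substituting constants into a DNF adds no terms.

There are $m^{O(h^2)}=2^{O(r^6\log r)}=n^{o(1)}$ candidate lists. We can check whether each is a sketch in time $h^k\,\mathrm{poly}(m)=n^{o(1)}$. Hence $L=n^{o(1)}$, and circuits for $f$ and $\mathcal D$ can be built in time $\mathrm{poly}(n)$. The sampler uses fewer than $n$ random bits.

Run the assumed algorithm for at most $2^{5r^8}$ steps, which exceeds $n^{(\log n)^{1/7}}$. Accept if it outputs a DNF that labels $\sqrt n$ fresh examples correctly. (A decision tree counts as a DNF with at most one term per leaf.)

- If $\varphi$ is satisfiable, then $f$ is a $(\log n)$-junta under $\mathcal D$. With probability at least $2/3$ the output has error at most $1/n$. We accept with probability at least $2/3-o(1)$.
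- If $\varphi$ is unsatisfiable, any output has at most $2^{5r^8}\le 2^{h\ell/2-1}$ terms. By Lemma 5(b), we accept with probability at most $(1-\frac1{4L})^{\sqrt n}=o(1)$.

Run this test twice and accept if either run accepts. This decides 3SAT with bounded error in time $2^{O(r^8)}=2^{O(m^{8/9})}$, which proves Theorem 1. ∎

## 3. Proofs of Theorems 2 and 3

We use the same pieces. The plan is to hide a bit $b$ in a table of pointers. A solution leads through the table to $b$. If there is no solution, the table looks uniformly random to every shallow tree.

### The table

Fix positive integers $t$ and $Q$, and let $G=\mathbb F_2^t$. Each sample of the table uses fresh hidden fingerprints and keys.

**Fingerprints.** For each unordered pair of distinct types $\{i,j\}$ and each variable $z$ common to groups $i$ and $j$, choose an independent uniform $w_{\{i,j\},z}\in G$. For a piece $a$ of type $i$, let $g(a)$ be the sum of $w_{\{i,j\},z}$ over all $j\ne i$ and all common variables $z$ that $a$ sets to true.

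Take pieces $a_1,\dots,a_k$, one of each type. In the sum of their fingerprints, $w_{\{i,j\},z}$ survives exactly when $a_i$ and $a_j$ disagree on $z$. Therefore
$$g(a_1)+\dots+g(a_k)\ \text{ is $0$ for a solution, and is uniform in $G$ otherwise.}\tag{1}$$

**Keys.** Choose independent uniform $K_i(u)\in G$ for $1\le i\le k$ and $u\in G$. Put $K_0(u)=0$. At level $i$, think of a pair $(u,v)\in G^2$ as encrypting the value $v+K_i(u)$.

**Cells.** The table for a bit $b$ has three kinds of cells.

- There is a *pointer cell* $(a,u,v)$ for each piece $a$ and each $(u,v)\in G^2$. If $a$ has type $i$, the cell holds a pair $(u',v')$, where $u'\in G$ is fresh and uniform and $v'$ is determined by
$$v'+K_i(u')=v+K_{i-1}(u)+g(a).\tag{2}$$
- There is an *exit cell* for each $(u,v)\in G^2$. It holds $b$ if $v=K_k(u)$, and a fresh fair bit otherwise.
- There are $Q+1$ *label cells*. They hold bits that are uniform subject to having parity $b$.

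Let $P_b$ be the distribution of the table, and let $U$ be the uniform distribution on strings of the same length. A sampler for $P_b$ can be built in time polynomial in $m$, $8^{m/k}$, $2^t$ and $Q$. A circuit recovers $b$ as the parity of the label cells.

Throughout, we assume that no tree repeats a query along a path.

**Lemma 6.**

(a) *If $\varphi$ is satisfiable, some decision tree of depth $2tk+1$ always recovers $b$ from the table.*

(b) *If $\varphi$ is unsatisfiable, then for each $b$ and every tree $T$ of depth at most $Q$,*
$$\big|P_b[T=1]-U[T=1]\big|\le\eta:=Q^22^{-t}.$$

*Proof.* (a) Fix a solution $a_1,\dots,a_k$ and start from $(u,v)=(0,0)$. For $i=1,\dots,k$, replace $(u,v)$ by the contents of cell $(a_i,u,v)$. By (1) and (2), the final pair satisfies $v+K_k(u)=0$. So its exit cell holds $b$.

(b) We may let each query reveal a whole cell. A leaf $\rho$ then specifies the contents of at most $Q$ cells. Call $\rho$ *good* if the values $u'$ in its pointer cells are distinct. Under $U$, the leaf reached fails to be good with probability at most $\binom Q2 2^{-t}$. We claim that every good leaf satisfies
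$$P_b(\rho)\ge(1-Q2^{-t})\,U(\rho).\tag{3}$$
Summing (3) over the good leaves with output $\beta$ gives $P_b[T=\beta]\ge U[T=\beta]-\eta$. Applying this to both $\beta=0$ and $\beta=1$ proves (b).

To prove (3), fix a good $\rho$ with $p$ pointer cells. Their first coordinates agree with $\rho$ with probability $2^{-tp}$. Given this, their second coordinates agree with $\rho$ exactly when $p$ equations
$$K_i(u')=K_{i-1}(u)+g(a)+v+v'\tag{4}$$
hold, in which $a,u,v,u',v'$ are constants specified by $\rho$.

The $p$ keys on the left sides are distinct, because $\rho$ is good. Call all other keys at levels $1,\dots,k$ *free*. For each choice of $g$ and the free keys, the equations have exactly one solution, found level by level. So they hold with probability $2^{-tp}$, and conditioning on them does not change the joint distribution of $g$ and the free keys.

Condition on these equations, and consider an exit cell $(u,v)$ of $\rho$. Expand $K_k(u)$ by substituting (4) as long as possible. There are two cases.

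- The expansion stops at a free key. That key is uniform and independent of $g$, so $K_k(u)$ is uniform.
- The expansion reaches level 0. Then $K_k(u)$ is a constant plus $g(a_1)+\dots+g(a_k)$, with one piece of each type. There is no solution, so this is uniform by (1).

Hence, with probability at least $1-Q2^{-t}$, no exit cell of $\rho$ has $v=K_k(u)$. In that event the exit cells of $\rho$, together with its at most $Q$ label cells, hold independent fair bits. Multiplying these probabilities gives (3). ∎

### Proof of Theorem 2

Take $k=m$, $d=m^3$, $Q=d^c$ and $t=\lceil\log(4Q^2)\rceil$, so that $\eta\le1/4$. Let $\mathcal D$ consist of $m$ independent tables for independent fair bits $b_1,\dots,b_m$. Let $f=b_1\oplus\dots\oplus b_m$, which is the parity of all the label cells. Pad with zeros so that $n$ is at least the number of random bits used. The instance is built in time $\mathrm{poly}(m)$.

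If $\varphi$ is satisfiable, Lemma 6(a) computes $f$ under $\mathcal D$ in depth $m(2tm+1)=O(m^2\log m)$. This is at most $d$ for large $m$.

Suppose $\varphi$ is unsatisfiable. For an assignment $\rho$ to at most $Q$ bits of one table, put
$$\Delta(\rho)=\tfrac12\big(P_0(\rho)-P_1(\rho)\big).$$
Let $V(\rho)$ be the maximum of $\sum_{\text{leaves }\sigma}|\Delta(\sigma)|$ over all trees that start from $\rho$ and end with at most $Q$ bits assigned in total. Then:

1. $V(\rho)\ge|\Delta(\rho)|$, since a tree may stop at once.
2. $V(\rho)\ge V(\rho^0)+V(\rho^1)$ whenever $\rho$ assigns fewer than $Q$ bits and $\rho^0,\rho^1$ are its two extensions to one further bit. This holds because a tree may query that bit first.
3. $V(\varnothing)\le2\eta\le1/2$. Indeed, if $T$ outputs 1 exactly on the leaves where $\Delta>0$, then $\sum_\sigma|\Delta(\sigma)|=P_0[T=1]-P_1[T=1]$, and Lemma 6(b) applies.

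Now let $T$ be a tree of depth at most $Q$ on all $m$ tables. Each node specifies partial assignments $\rho_1,\dots,\rho_m$. Give it weight $\prod_jV(\rho_j)$. A query changes only one factor, so by property 2 each node weighs at least as much as its two children together. The leaves therefore have total weight at most $V(\varnothing)^m$.

By independence of the tables and properties 1 and 3,
$$\big|\mathbb E\,(-1)^{T+f}\big|\ \le\sum_{\text{leaves}}\ \prod_{j=1}^m|\Delta(\rho_j)|\ \le\ V(\varnothing)^m\ \le\ 2^{-m}.$$
So $T$ has error at least $\frac12-2^{-m-1}>\frac12-2^{-d^{1/3}}$. ∎

### Proof of Theorem 3

Take $k=\lceil\sqrt{m/\log m}\,\rceil$, $Q=m^2$ and $t=\lceil5\log m\rceil$, so that $\eta\le1/m$. Let $\mathcal D$ be a single table for a fair bit $b$, and let $f$ be the parity of its label cells.

The length of the table, the size of its sampler and the number $2^{2tk+1}$ are all $2^{O(\sqrt{m\log m})}$. Pad with zeros to a length $n=2^{\Theta(\sqrt{m\log m})}$ that exceeds all three. If $\varphi$ is satisfiable, then $f$ is a size-$n$ tree under $\mathcal D$ by Lemma 6(a).

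Suppose $\varphi$ is unsatisfiable. Let $T$ be a tree with at most $n^{\log n}=2^{O(m\log m)}$ leaves, and substitute the padding zeros into it. Under $U$, it makes more than $Q$ queries with probability at most $2^{O(m\log m)}2^{-Q}=o(1)$.

For each $b$, the event that $T$ outputs $1-b$ within $Q$ queries is decided by a depth-$Q$ tree. By Lemma 6(b), the error of $T$ is therefore at least
$$\frac12\sum_{b\in\{0,1\}}\Big(U[T\text{ outputs }1-b\text{ within }Q\text{ queries}]-\eta\Big)=\frac12-o(1).$$

Run the assumed algorithm for $\tau(n)$ steps. Accept if it outputs a tree whose empirical error on $m$ fresh examples is below $\frac12(\varepsilon+\frac12)$. By Chebyshev's inequality, a satisfiable formula is accepted with probability at least $2/3-o(1)$, and an unsatisfiable one with probability $o(1)$. Two runs decide 3SAT in time $\mathrm{poly}(n,\tau(n))$.

Finally, $(\log n)^2/\log\log n=\Theta(m)$. So $\tau(n)=n^{\lambda\log n/\log\log n}$ would put 3SAT in randomized time $2^{O(\lambda m)}$. For a small enough constant $\lambda>0$, this contradicts randomized ETH. ∎

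## References

- [ABFKP] M. Alekhnovich, M. Braverman, V. Feldman, A. Klivans, T. Pitassi. The complexity of properly learning simple concept classes. *JCSS*, 2008.
- [AM] A. Atserias, M. Müller. Automating resolution is NP-hard. *JACM*, 2020.
- [B] N. Bshouty. Superpolynomial lower bounds for learning monotone classes. arXiv:2301.08486.
- [BKLS] J. Brody, J. Kim, P. Lerdputtipongporn, H. Srinivasulu. A strong XOR lemma for randomized query complexity. 2020.
- [CRGS] B. Cavalar, S. de Rezende, M. Gray, R. Santhanam. ETH-hardness of learning monotone circuits and approximating their size. CCC 2026. arXiv:2607.12331.
- [D] A. Drucker. Improved direct product theorems for randomized query complexity. *Computational Complexity*, 2012.
- [dR] S. de Rezende. Automating tree-like resolution in time $n^{o(\log n)}$ is ETH-hard. ECCC TR21-033.
- [DS] I. Dinur, D. Steurer. Analytical approach to parallel repetition. STOC 2014.
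- [EH] A. Ehrenfeucht, D. Haussler. Learning decision trees from random examples. *Information and Computation*, 1989.
- [GR] V. Guruswami, X. Ren. Almost optimal FPT inapproximability for $k$-SetCover. arXiv:2609.19685.
- [IPZ] R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *JCSS*, 2001.
- [KST] C. Koch, C. Strassle, L.-Y. Tan. Superpolynomial lower bounds for decision tree learning and testing. SODA 2023. arXiv:2210.06375.
- [KST24] C. Koch, C. Strassle, L.-Y. Tan. Fast decision tree learning solves hard coding-theoretic problems. arXiv:2409.13096.
- [L] B. Lin. A simple gap-producing reduction for the parameterized set cover problem. ICALP 2019.
- [LWE] Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514.
- [LZ] B. Lin, X. Zheng. Near-logarithmic inapproximability of parameterized set cover. arXiv:2609.19623.
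- [M] D. Moshkovitz. The projection games conjecture and the NP-hardness of $\ln n$-approximating Set-Cover. *Theory of Computing*, 2015.
- [S] R. Shaltiel. Towards proving strong direct product theorems. *Computational Complexity*, 2003.
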